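\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\SL}{SL}
\newcommand{\C}{\mathbb C}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}[subsection]{Example}
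\numberwithin{equation}{section}

\begin{document}

\title{Coulomb branches with a symplectic singularity as matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Coulomb branches of Braverman, Finkelberg and Nakajima are attached to a reductive group $G$ and a representation $N$, and they are known to have symplectic singularities. Physics predicts that any $3d$ $\mathcal N=4$ theory with a symmetry $G$ can be gauged, whether or not it comes from a representation. We construct the resulting Coulomb branch $\cM(G,Y,N)$ from an arbitrary conical symplectic singularity $Y$, which plays the role of the Coulomb branch before gauging. We prove that $\cM(G,Y,N)$ is of finite type, satisfies the monopole formula, and has symplectic singularities. As a test, we verify Argyres--Seiberg duality on Hilbert series.
\end{abstract}

\maketitle

\section{Introduction}

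Let $G$ be a connected complex reductive group with coweight lattice $\Lambda$, Cartan subalgebra $\ft=\Lambda\otimes\C$ and Weyl group $W$. To a representation $N$ of $G$, Braverman, Finkelberg and Nakajima attach an affine variety $\cM_C(G,N)$, the Coulomb branch \cite{BFN1}. The basic examples are the generalized affine Grassmannian slices \cite{BFN2}. They conjectured that Coulomb branches have symplectic singularities. This was proven for a large class of quivers by Weekes \cite{Wee}, for generalized slices in a different way by Zhou \cite{Zh}, and for all $(G,N)$ by Bellamy \cite{Bel}.

In physics a representation is only the simplest kind of matter. One can gauge a flavor symmetry $G$ of any $3d$ $\mathcal N=4$ superconformal theory, and dualities make this unavoidable. For instance, the dual of the $\SL_3$ theory with six flavors is obtained by gauging an $\SL_2$ symmetry of a theory whose Coulomb branch is the Kleinian singularity of type $E_6$ \cite{AS}. The Coulomb branch of the gauged theory is expected to be determined by the Coulomb branch $Y$ of the original theory, together with its deformations and line bundles. On Hilbert series this is the gluing formula of Cremonesi, Hanany, Mekareeya and Zaffaroni \cite{CHMZ}.

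The existing mathematical constructions start from the Higgs side. They apply to symplectic representations \cite{BDFRT,Tel2} and to ring objects on the affine Grassmannian, such as the regular sheaf \cite{BFN3}. Ginzburg \cite{Gin} proved finite generation and normality for the restrictions of the regular sheaf to reductive subgroups, which is the case where $Y$ is a nilpotent cone. A general $Y$, for example a symplectic quotient singularity, a wild quiver variety or a cover of a nilpotent orbit, comes with no Higgs side. This leads to the following question.

\begin{question}\label{Q}
Can every conical symplectic singularity $Y$ be gauged, and does the result have symplectic singularities?
\end{question}

In this paper we answer both parts affirmatively. In Section \ref{Sec: Abelian} we attach to $Y$ a reductive \emph{flavor group} $F_Y$, whose Weyl group is the Namikawa Weyl group of $Y$. We define a \emph{flavor symmetry} of $Y$ by $G$, and show that every homomorphism $G\to F_Y$ gives one. Given a flavor symmetry and a representation $N$ of $G$, we define in Section \ref{Sec: Monopole} an affine scheme $\cM(G,Y,N)$. It is $\cM_C(G,N)$ when $Y$ is a point.

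We allow rational degrees, and give symplectic forms and linear functions on $\ft$ degree $1$. For a dominant coweight $\lambda$ put
$$\Delta(\lambda)=\tfrac12\sum_{\chi}|\langle\chi,\lambda\rangle|-\sum_{\alpha>0}\langle\alpha,\lambda\rangle ,$$
where $\chi$ runs over the weights of $N$ with multiplicity. Let $P_G(q;\lambda)$ be the Hilbert series of $\C[\ft]^{W_\lambda}$. The coweight $\lambda$ determines a nef divisor class on some $\mathbb Q$-factorial terminalization of $Y$, and we let $H_Y(q;\lambda)$ be the Hilbert series of its space of sections (see Lemma \ref{Lemma: Sections}).

\begin{theorem}\label{Thm: Monopole}
$\cM(G,Y,N)$ is an irreducible affine variety of dimension $\dim Y+2\dim\ft$, flat over $\ft/W$. The graded dimension of its coordinate ring is
$$\sum_{\lambda\ \mathrm{dominant}}q^{\Delta(\lambda)}\,P_G(q;\lambda)\,H_Y(q;\lambda).$$
\end{theorem}

\noindent As for ordinary Coulomb branches, some coefficients may be infinite. In Section \ref{Sec: Symplectic} we prove the conjecture of \cite{BFN1} in this generality:

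\begin{theorem}\label{Thm: Symplectic}
$\cM(G,Y,N)$ has symplectic singularities.
\end{theorem}

\noindent In particular, if the series in Theorem \ref{Thm: Monopole} is $1$ plus terms of positive degree, then $\cM(G,Y,N)$ is again a conical symplectic singularity, and the construction can be repeated.

Our definition follows the abelianization picture of \cite{BDG} and \cite[\S5]{BFN1}. We first gauge the maximal torus, and then blow up along the root hyperplanes as in \cite{BFM}; for representations see also \cite{BF,Web}. The first step is a higher rank form of Kaledin's twistor deformation \cite{Kal}, and for the nilpotent cone it is the setting of \cite{GK}. The gluing data along the hyperplanes are those of Donagi and Gaitsgory \cite{DG}, and the use of a scaling mass for $N$ is taken from Teleman \cite{Tel1}.

The main difficulty is to show that there are enough monopole operators. In \cite{BFN1} they are fundamental classes of closures of strata, and here there is no space whose homology could provide them. We obtain them in Section \ref{Sec: Extension} from the minimal model program and adjunction. We end the paper with two tests of the definition: gauging in stages for type $A$ Kleinian singularities, and Argyres--Seiberg duality on Hilbert series. Quantizations and hyperk\"ahler metrics are not considered.

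\section{Gauging the Maximal Torus}\label{Sec: Abelian}

Fix a conical symplectic singularity $Y$ of dimension $2d$ and a $\mathbb Q$-factorial terminalization $X\to Y$. Put $\fP=H^2(X^{\reg},\C)$. The Namikawa Weyl group $W_Y$ acts on $\fP$ as a reflection group. We recall the following results; see \cite[Theorem 5.5]{Na2}, \cite{Na3}, \cite[\S2, in particular Remark 10]{Na4}, and \cite[Chapters 4 and 5]{LMM} for the Picard groups.

\begin{theorem}\label{Thm: Namikawa}
There are graded flat Poisson deformations $\cX_{\fP}\to\fP$ of $X$ and $\overline{\cY}\to\fP/W_Y$ of $Y$, and a projective morphism $\cX_\fP\to\cY_\fP:=\fP\times_{\fP/W_Y}\overline\cY$, with the following properties.
\begin{itemize}
\item[(1)] $\cY_\fP$ is affine and positively graded, and $\cX_\fP\to\fP$ is analytically locally trivial. For each $p\in\fP$, the map of fibers $X_p\to Y_p$ is a crepant birational morphism of irreducible varieties with symplectic singularities. It is an isomorphism for general $p$.
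\item[(2)] $\Pic:=\Pic(\cX_\fP^{\reg})$ is finitely generated and restricts isomorphically to $\Pic(X^{\reg})$. Every class has a multiple which extends to $\cX_\fP$, and $c_1$ identifies $\Pic\otimes\C$ with $\fP$.
\item[(3)] The period map is the identity. That is, if $L_i\in\Pic$ form a basis of $\fP$ with dual coordinates $p_i$, then the relative symplectic form $\omega$ has class $\sum p_i\,c_1(L_i)$ in $H^2_{\mathrm{dR}}(\cX_\fP^{\reg}/\fP)$. The class $p\in\Pic\otimes\C$ has degree zero on every compact curve in $X_p$.
\end{itemize}
\end{theorem}

Let $U_\fP\subset\cY_\fP$ be the smooth locus of the map to $\fP$. By (1) it is also an open subset of $\cX_\fP^{\reg}$, with complement of codimension at least $2$. So $W_Y$ acts on $\Pic=\Pic(U_\fP)$. By (3) and the invariance of $\omega$, this action is compatible with the one on $\fP$. For a linear map $\fs\to\fP$ we write $\cX_\fs,\cY_\fs,U_\fs$ for the base changes.

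\begin{lemma}\label{Lemma: Negativity}
Suppose that the class of $L\in\Pic$ lies in the image of $\fs$. Then every section of $L$ on $U_\fs$ extends to $\cX_\fs^{\reg}$.
\end{lemma}

\begin{proof}
$U_\fs$ is dense in every fiber, so every divisor in its complement dominates $\fs$. Let $p\in\fs$ be very general. The degree on a compact curve in $X_p$ is a rational linear form on $\fP$ which vanishes at $p$, hence on all of $\fs$. So $L$ is numerically trivial for $X_p\to Y_p$. By the negativity lemma \cite[Lemma 3.39]{KM}, the section has no pole along an exceptional divisor.
\end{proof}

\subsection{The flavor group}
For a reflection $s\in W_Y$, let $K_s\subset\Pic$ be the group of line bundles which are trivial on $U_{\fP^s}$. Since $s$ acts trivially on $U_{\fP^s}$, we have $(1-s)\Pic\subset K_s$. If $L\in K_s$ has class in $\fP^s$, apply Lemma \ref{Lemma: Negativity} to a trivialization and to its inverse. It shows that $L$ is trivial on $X^{\reg}$, so $L=0$. Thus $K_s$ embeds in $\fP/\fP^s$ and is infinite cyclic.

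We call the two generators of $K_s$ coroots. For a coroot $\beta^\vee\in K_s$, define the root $\beta$ by $L-sL=\langle\beta,L\rangle\beta^\vee$. Every coroot is an integral combination of the simple coroots, so the coroots span a torsion-free group. Choose a torsion-free subgroup $\Lambda_Y\subset\Pic$ of finite index containing them, and take $\Lambda_Y=\Pic$ if there is no torsion. We obtain a root datum, and $F_Y$ is the corresponding reductive group, with coweight lattice $\Lambda_Y$. For a Kleinian singularity, $F_Y$ is the adjoint group of the same type.

Now let $\iota:\Lambda\to\Pic$ be a homomorphism. It induces a linear map $\ft\to\fP$, and we abbreviate $\cX_\ft,\cY_\ft,U_\ft$ to $\cX,\cY,U$. Let $L_\lambda$ be the pullback of $\iota(\lambda)$ to $U$. For a root $\alpha$ of $G$, let $U_\alpha\subset U$ be the divisor $\alpha=0$. Put $\fc=\ft/W$.

\begin{definition}
The homomorphism $\iota$ is a \emph{flavor symmetry} of $Y$ by $G$ if:
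\begin{itemize}
\item[(F1)] the map $\ft\to\fP/W_Y$ factors through $\fc$, so that $W$ acts on $\cY$ and $\cY=\ft\times_\fc(\cY/W)$;
\item[(F2)] $w^*L_{w\lambda}\cong L_\lambda$ for all $w\in W$ and $\lambda\in\Lambda$;
\item[(F3)] $L_{\alpha^\vee}$ is trivial on $U_\alpha$ for every root $\alpha$.
\end{itemize}
\end{definition}

Every homomorphism $G\to F_Y$ gives a flavor symmetry. Indeed, the action of any $w\in W$ on $\iota(\Lambda)$ is induced by an element of $W_Y$, which gives (F1) and (F2). Moreover $\iota(\alpha^\vee)$ lies in the coroot lattice of the centralizer in $F_Y$ of the image of $\ker\alpha\subset\ft$, which gives (F3).

From now on we fix a flavor symmetry. Choose a basis $\lambda_1,\dots,\lambda_r$ of $\Lambda$, with dual coordinates $x_1,\dots,x_r$ on $\ft$. Tensor products of the $L_{\lambda_i}$ make $\mathscr C=\bigoplus_\lambda L_\lambda$ a sheaf of algebras on $U$. Its relative spectrum $P^\circ$ is a torsor over $U$ under the dual torus $T^\vee=\Spec\C[\Lambda]$. Put
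$$C_\lambda=\Gamma(U,L_\lambda),\qquad C=\bigoplus_{\lambda\in\Lambda}C_\lambda,\qquad P=\Spec C .$$
The variety $\cY$ is normal, and $\cY\setminus U$ has codimension at least $2$. So $C_0=\C[\cY]$, each $C_\lambda$ is a reflexive $C_0$-module of rank one, and $P^\circ$ is the preimage of $U$ in $P$.

\begin{lemma}\label{Lemma: Weyl}
The action of $W$ on $U$ lifts to $\mathscr C$, with $wL_\lambda=L_{w\lambda}$. There are nowhere vanishing sections $\rho_\alpha$ of $L_{\alpha^\vee}|_{U_\alpha}$ such that $w\rho_\alpha=\rho_{w\alpha}$ and
\begin{equation}\label{Eq: Wall}
s_\alpha(f)=f\rho_\alpha^{-\langle\alpha,\lambda\rangle}\qquad\text{for }f\in L_\lambda|_{U_\alpha}.
\end{equation}
These data are unique up to the action of $T^\vee$.
\end{lemma}

\begin{proof}
The functions on each of $U$, $U_\alpha$ and $Y^{\reg}$ form a positively graded domain, so the units are constant. By (F2), the lifts of a given $w$ form a $T^\vee$-torsor, and they correspond bijectively to the lifts over the central fiber $Y^{\reg}$.

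Using (F3), trivialize $L_{\alpha^\vee}|_{Y^{\reg}}$ for the simple roots $\alpha$. Extend multiplicatively to trivializations $\rho(\gamma)$ for all $\gamma$ in the coroot lattice. This choice is unique up to $T^\vee$. The rule $w(f)=f\rho(w\lambda-\lambda)$ for $f\in L_\lambda$ defines an action of $W$ over $Y^{\reg}$, hence over $U$. Let $\rho_\alpha$ be the trivialization on $U_\alpha$ which extends $\rho(\alpha^\vee)$. The asserted identities hold up to constants, and they hold exactly on $Y^{\reg}$.
\end{proof}

The conical action on $U$ also lifts to $\mathscr C$, and two lifts differ by a cocharacter of $T^\vee$. Averaging gives a $W$-invariant grading of $C$, unique up to a $W$-invariant linear function of $\lambda$. We fix one. Since $s_\alpha\rho_\alpha=\rho_\alpha^{-1}$, each $\rho_\alpha$ has degree $0$.

\begin{lemma}\label{Lemma: Theta}
There is a $W$-invariant $1$-form $\theta$ of degree $1$ on $P^\circ$ with the following property. For any local generators $e_i$ of $L_{\lambda_i}$,
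$$\theta=\theta_0+\sum_i x_i\dlog e_i ,$$
where $\theta_0$ is a local $1$-form on $U$, and $d\theta_0$ restricts to $\omega$ on the fibers of $U\to\ft$.
\end{lemma}

\begin{proof}
$\cX$ is Cohen--Macaulay, its singular locus has codimension at least $3$, and $H^1(\cX,\cO)=0$. So $H^1(\cX^{\reg},\cO)=0$. It follows that the equality $[\omega]=\sum x_ic_1(L_{\lambda_i})$ of Theorem \ref{Thm: Namikawa}(3) already holds in $\mathbb H^2(\Omega^{\ge1}_{\cX^{\reg}/\ft})$. With the appropriate sign convention for $c_1$, this says that there are local relative $1$-forms $\theta_0$ with $d\theta_0=\omega$, such that the forms $\theta_0+\sum x_i\dlog e_i$ glue.

The obstruction to lifting the $\theta_0$ compatibly to absolute forms lies in $H^1(\cX^{\reg},\cO)\otimes\ft^*=0$. The stated property does not depend on the $e_i$, and it is an affine-linear condition on $\theta$. So we can average over $W$ and take the component of degree $1$.
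\end{proof}

\subsection{Singularities of $P$}
Let $K=\C(\cY)$ and $\eta=\omega^d\wedge dx_1\wedge\dots\wedge dx_r$. The form $\eta$ trivializes the canonical sheaves of $\cX$ and $\cY$. For a rational top form $\Xi$ and a divisorial valuation $v$, write $a(v,\Xi)=1+\ord_v\Xi$. If $\dv\Xi=-D$ on a normal variety $Z$, this is the log discrepancy of $v$ for the pair $(Z,D)$. All our estimates come from the next lemma.

\begin{lemma}\label{Lemma: Discrepancy}
Let $\ell_1,\dots,\ell_k$ be affine functions on $\ft$ with independent differentials, and let
$$\Xi=\frac{\eta}{\ell_1\cdots\ell_k}\wedge\dlog z_1\wedge\dots\wedge\dlog z_l .$$
Let $v$ be a divisorial valuation of $K(z_1,\dots,z_l)$ which is nonnegative on $\C[\cY]$. Then $a(v,\Xi)\ge0$. If $a(v,\Xi)=0$, then the center of $v$ on $\cY$ meets $U$. If in addition $k=0$, then $v$ is trivial on $K$ and some $v(z_i)\neq0$.
\end{lemma}

\begin{proof}
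The valuation has a center on $\cX\times(\mathbb P^1)^l$. There $-\dv\Xi$ is the sum of the $\dv\ell_i$ and the toric boundary. By local triviality, this pair is analytically locally the product of $X$ with a simple normal crossing pair. Since $X$ has canonical singularities, the pair is log canonical, and its log canonical centers are the strata of the boundary. The image in $\cY$ of each stratum is a union of fibers, so it meets $U$. If $k=0$, each stratum dominates $\cX$ and lies in the toric boundary.
\end{proof}

We will use repeatedly the following fact: if an open subset of a normal affine variety has the same ring of functions, then its complement has codimension at least $2$. The next statement is in the spirit of the results on Cox rings in \cite{GOST}.

\begin{proposition}\label{Prop: P}
$P$ is a normal variety with canonical singularities, and $(P,\dv\alpha)$ is plt for every root $\alpha$. The map $P\to\ft$ is flat, and every fiber is integral and meets $P^\circ$.
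\end{proposition}

\begin{proof}
$\cY$ is affine with canonical singularities, so $C$ is finitely generated by \cite[Corollaries 1.3.2, 1.4.3]{BCHM}. Since $C=\C[P^\circ]$, the variety $P$ is normal and $P\setminus P^\circ$ has codimension at least $2$. Its canonical sheaf is trivialized by
$$\eta_P=\eta\wedge\dlog e_1\wedge\dots\wedge\dlog e_r ,$$
where $e_i$ is any nonzero rational section of $L_{\lambda_i}$.

By Lemma \ref{Lemma: Discrepancy}, $(P,\sum_{i\le k}\dv\ell_i)$ is log canonical, and all its log canonical centers meet $P^\circ$. The map $P^\circ\to\ft$ is smooth. So the cases $k=0$ and $k=1$ give the first assertion, and in particular $P$ is Cohen--Macaulay.

Now take $k=r$, with the $\ell_i$ vanishing at a point $p$. An intersection of log canonical centers is a union of log canonical centers \cite[Theorem 9.1]{Fuj}. So every component of the fiber over $p$ meets $P^\circ$. The fiber is therefore irreducible, generically reduced and of codimension $r$. Flatness and reducedness follow from the Cohen--Macaulay property.
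\end{proof}

Thus $C_\lambda$ is a graded free $\C[\ft]$-module, and $\overline C_\lambda=C_\lambda/\ft^*C_\lambda$ embeds in $\Gamma(Y^{\reg},L_\lambda)$. We define $H_Y(q;\lambda)$ to be the Hilbert series of $\overline C_\lambda$. By \eqref{Eq: Wall}, the stabilizer $W_\lambda$ acts trivially on $\overline C_\lambda$. Hence, as graded modules,
\begin{equation}\label{Eq: Invariants}
C_\lambda^{W_\lambda}\cong\C[\ft]^{W_\lambda}\otimes\overline C_\lambda .
\end{equation}

By \cite{Na4}, a given class $\iota(\lambda)$ becomes nef after we apply an element of $W_Y$ and change $X$. These operations do not change $C$. So the next lemma gives the description of $H_Y$ stated in the introduction.

\begin{lemma}\label{Lemma: Sections}
If $\iota(\lambda)$ is nef on $X$, then $\overline C_\lambda=\Gamma(X^{\reg},\iota(\lambda))$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the reflexive extension of $\iota(\lambda)$ to $\cX$. By Lemma \ref{Lemma: Negativity}, $C_\lambda=\Gamma(\cX,\mathcal L)$. The sheaf $\mathcal L$ is $\mathbb Q$-Cartier, so it is Cohen--Macaulay \cite[Corollary 5.25]{KM}. It is nef over $\cY$, because the conical action degenerates any compact curve into $X$. By Kawamata--Viehweg vanishing it has no higher cohomology. The Koszul complex of $x_1,\dots,x_r$ now gives $\overline C_\lambda=\Gamma(X,\mathcal L|_X)$. The sheaf $\mathcal L|_X$ is Cohen--Macaulay, so this is its space of sections on $X^{\reg}$.
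\end{proof}

\section{Extension of Monopole Operators Across a Wall}\label{Sec: Extension}

For a root $\alpha$, let $Z_\alpha\subset P^\circ$ be the smooth subscheme of codimension $2$ given by $\alpha=0$ and $\rho_\alpha=1$. Let $\mathcal I_\alpha$ be its ideal sheaf. Note that $Z_{-\alpha}=Z_\alpha$, and that $W$ permutes the $Z_\alpha$. In this section we prove the key existence result.

\begin{proposition}\label{Prop: Extension}
Let $\sigma\in C_\lambda$ and suppose that $n=\langle\alpha,\lambda\rangle>0$. Then there is an element
$$x=\sigma+\sigma_1+\dots+\sigma_n,\qquad \sigma_i\in C_{\lambda-i\alpha^\vee},$$
which is a section of $\mathcal I_\alpha^n$, and such that $x/\alpha^n$ is $s_\alpha$-invariant.
\end{proposition}

Locally on $U$, the section $\rho_\alpha$ extends to a generator $e$ of $L_{\alpha^\vee}$, and $\sigma(1-e^{-1})^n$ lies in $\mathcal I_\alpha^n$. Globally there is in general no such $e$, and the groups $H^1(U,L_\nu)$ which contain the obstructions need not vanish. We treat all $n$ and $\lambda$ at once, by showing that the leading terms $\sigma$ which can be extended form a normal ring. Write $s=s_\alpha$ and $\rho=\rho_\alpha$.

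\subsection{An auxiliary ring}
Grade the polynomial ring $C[y,t]$ by $\mathbb Z\times\Lambda$, with $C_\nu$ in degree $(0,\nu)$, $y$ in degree $(1,0)$ and $t$ in degree $(1,\alpha^\vee)$. Let $\widehat Z\subset P^\circ\times\mathbb A^2$ be the smooth irreducible subvariety $\alpha=0$, $t=\rho y$. Let $I_j\subset C[y,t]$ be the ideal of functions vanishing to order at least $j$ along $\widehat Z$. Put
$$S=\bigcup_{j\ge0}\alpha^{-j}I_j,\qquad Q=\Spec S .$$
Locally on $U$, with $e$ as above, $S$ becomes the polynomial ring
\begin{equation}\label{Eq: Local}
\mathscr C[t,\tau],\qquad \tau=\frac{y-te^{-1}}{\alpha}.
\end{equation}
So the preimage $Q^\circ\subset Q$ of $U$ is a vector bundle of rank $2$ over $P^\circ$, and $S=\C[Q^\circ]$ is normal.

\begin{lemma}
$S$ is finitely generated.
\end{lemma}

\begin{proof}
The pair $(P\times\mathbb A^2,\dv\alpha)$ is plt by Proposition \ref{Prop: P}. The exceptional divisor $E$ of the blow-up of $\widehat Z$ has log discrepancy $1$. Choose $g\in I_1$ not divisible by $\alpha$. For $0<\epsilon'\ll\epsilon\ll1$, the boundary $(1-\epsilon')\dv\alpha+\epsilon\dv g$ is klt, and $E$ has log discrepancy less than $1$.

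By \cite[Corollary 1.4.3]{BCHM} there is a $\mathbb Q$-factorial projective birational model whose only exceptional divisor is $E$. It is a relative Mori dream space \cite[Corollary 1.3.2]{BCHM}. Hence the section ring $\bigoplus_jI_j$ of $-E$ is finitely generated, and so is its quotient $S$.
\end{proof}

\begin{lemma}\label{Lemma: Normal}
$D=\Spec S/tS$ is a normal variety, and $D^\circ=D\cap Q^\circ$ is $P^\circ\times\mathbb A^1$ with coordinate $\tau=y/\alpha$. If $\Gamma\subset D$ is a prime divisor along which $\tau$ has a pole, then $\ord_\Gamma y=0$ and $\ord_\Gamma\alpha>0$.
\end{lemma}

\begin{proof}
The complement of $Q^\circ$ has codimension at least $2$. So $D$ is integral, and the description of $D^\circ$ follows from \eqref{Eq: Local}. Also by \eqref{Eq: Local}, the form $\Theta=\alpha^{-1}\eta_P\wedge dy\wedge dt$ trivializes the canonical sheaf of $Q$.

Lemma \ref{Lemma: Discrepancy} applies to $\Theta/(yt)$. For a divisorial valuation $v$ with center on $Q$ it gives
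$$a(v,\Theta/t)=v(y)+a(v,\Theta/(yt))\ge0 ,$$
with equality only if the center meets $Q^\circ$. Since $D^\circ$ and $Q^\circ$ are smooth, $(Q,D)$ is plt. Hence $D$ is normal \cite[Proposition 5.51]{KM}.

Since $D$ is a Cartier divisor and is smooth at the generic point of $\Gamma$, the variety $Q$ is smooth there as well. So the residue $\pm\eta_P\wedge d\tau$ of $\Theta/t$ has order $0$ along $\Gamma$. On $D$ we have $y=\alpha\tau$, and therefore
$$1=a(\Gamma,\eta_P\wedge d\tau)=\ord_\Gamma y+a\left(\Gamma,\alpha^{-1}\eta_P\wedge\dlog\tau\right).$$
The function $\tau$ is regular on $D^\circ$, so the image of $\Gamma$ in $\cY$ misses $U$. By Lemma \ref{Lemma: Discrepancy}, the last term is a positive integer. Hence $\ord_\Gamma y=0$, and $\ord_\Gamma\alpha=-\ord_\Gamma\tau>0$.
\end{proof}

So far the reflection has not been used. Extend $s$ to $C[y,t]$ by exchanging $y$ and $t$. It preserves $\widehat Z$, so it acts on $S$.

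\begin{lemma}\label{Lemma: Symmetry}
Let $f\in S$ have degree $(k,\nu)$, and suppose that $j=\langle\alpha,\nu\rangle-k\ge0$. Then $y^jf-t^js(f)\in\alpha S$.
\end{lemma}

\begin{proof}
On the divisor $\alpha=0$ in $Q^\circ$ we have $t=\rho y$. So it is enough to show that $s(f)=f\rho^{k-\langle\alpha,\nu\rangle}$ on this divisor, for every local section $f$ of degree $(k,\nu)$. We check this on the generators in \eqref{Eq: Local}. For $\mathscr C$ it is \eqref{Eq: Wall}, and for $t$ it is clear. The function $e\,s(e)-1$ is $s$-invariant and vanishes on $U_\alpha$, so it is divisible by $\alpha^2$. Therefore
$$s(\tau)=\frac{y\,s(e)^{-1}-t}{\alpha}\equiv e\tau\pmod\alpha .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: Extension}]
We may assume $\sigma\ne0$. We claim that $\sigma\tau^n$ is regular on $D$. Suppose not. Since $\sigma$ is regular and $D$ is normal,
$$\min_\Gamma\frac{\ord_\Gamma\sigma}{-\ord_\Gamma\tau}=\frac kl<n,$$
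where $\Gamma$ runs over the poles of $\tau$, and $k\ge0$, $l>0$ are integers. Then $\sigma^l\tau^k$ is regular on $D$, and has order $0$ along some pole $\Gamma$. Lift it to an element $f\in S$ of degree $(k,l\lambda)$. Lemma \ref{Lemma: Symmetry} applies with $j=ln-k>0$, and shows that $\alpha$ divides $y^jf$ on $D$. By Lemma \ref{Lemma: Normal}, $f$ vanishes along $\Gamma$. This contradiction proves the claim.

Let $f\in S$ be a lift of $\sigma\tau^n$ of degree $(n,\lambda)$. This degree is preserved by $s$. Lemma \ref{Lemma: Symmetry} with $j=0$ gives $f=f_0+\alpha f_1$, where $f_0,f_1\in S$ are $s$-invariant and have degree $(n,\lambda)$. The derivation $\xi=\alpha(y\partial_y-t\partial_t)$ preserves $S$ by \eqref{Eq: Local}. It commutes with $s$, and modulo $t$ it acts in degree $(n,\lambda)$ as multiplication by $n\alpha$. Replacing $f$ by $f_0+\xi(f_1)/n$, we may assume that $f$ is $s$-invariant.

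Finally, let $x$ be the value of $\alpha^nf$ at $y=t=1$. Locally $f$ is a form of degree $n$ in $t$ and $\tau$. So $x$ is a form of degree $n$ in $\alpha$ and $1-e^{-1}$, and is a section of $\mathcal I_\alpha^n$. Its weights are $\lambda-i\alpha^\vee$ with $0\le i\le n$, and its component of weight $\lambda$ is $\sigma$.
\end{proof}

\section{The Monopole Formula}\label{Sec: Monopole}

In this section we define $\cM(G,Y,N)$ and prove Theorem \ref{Thm: Monopole}. Let $m$ be a variable of degree $1$, and let $\delta=\prod_{\alpha>0}\alpha$. Put
$$f_\lambda=\prod_\chi(\chi+m)^{\max(0,-\langle\chi,\lambda\rangle)},\qquad C^N_m=\bigoplus_{\lambda\in\Lambda}f_\lambda\,C_\lambda[m].$$
This is a $W$-stable subring of $C[m]$. It is finitely generated, being the ring of invariants of a torus in the tensor product over $\C[\ft]$ of $C$ and the hypertoric ring $\bigoplus_\lambda f_\lambda\C[\ft][m]e^\lambda$.

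\begin{definition}\label{Def: Main}
Let $\widetilde A_m$ be the ring of fractions $g/\delta^k$, where $g\in C^N_m$ vanishes to order at least $k$ along $Z_\alpha\times\mathbb A^1$ for every root $\alpha$. Put
$$A_m=\widetilde A_m^{\,W},\qquad A=A_m/mA_m,\qquad \cM(G,Y,N)=\Spec A .$$
\end{definition}

We grade these rings after shifting the grading of $C_\lambda$ by $\frac12\sum_\chi\langle\chi,\lambda\rangle$. The definition is local on $U/W$. It gives a quasi-coherent sheaf $\mathscr A$ on $U/W$ with $\Gamma(\mathscr A)=A_m$.

Call a finite set $\Pi$ of dominant coweights \emph{saturated} if it is closed under going down in the dominance order. Let $\mathscr A_\Pi\subset\mathscr A$ consist of the sections whose weights lie in $W\Pi$. For dominant $\lambda$ put $d_\lambda=\prod_{\alpha>0}\alpha^{\langle\alpha,\lambda\rangle}$. Both $d_\lambda$ and $f_\lambda$ are $W_\lambda$-invariant.

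\subsection{The local model}
Let $B_m$ be the Coulomb branch ring of $(G,N)$, deformed by the mass $m$ of the scaling action on $N$. Thus $\cM_C(G,N)=\Spec B_m/mB_m$. Abelianization embeds $B_m$ in the $W$-invariants of $\C[\ft][m,\delta^{-1}]\otimes\C[\Lambda]$. Put $\widetilde B_m=\C[\ft]\otimes_{\C[\fc]}B_m$. We need the following facts from \cite[\S\S5, 6]{BFN1} and \cite{BFM}.
\begin{itemize}
\item[(B1)] Let $\lambda$ be maximal in a saturated set $\Pi$. The coefficients of $e^\lambda$ in the elements of $B_m$ with weights in $W\Pi$ form the module $f_\lambda d_\lambda^{-1}\C[\ft]^{W_\lambda}[m]$. In particular, $B_m$ is free over $\C[\fc][m]$.
\item[(B2)] $\widetilde B_m$ contains all $f_\lambda e^\lambda$, and it is contained in the corresponding ring for $N=0$. After localization at the prime $(\alpha)$ of $\C[\ft][m]$, the latter ring is generated by $\C[\Lambda]$ and $(e^{\alpha^\vee}-1)/\alpha$.
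\item[(B3)] $\cM_C(G,N)$ is normal, and $\sum dx_i\wedge\dlog e^{\lambda_i}$ extends to a symplectic form $\Omega_C$ on its smooth locus.
\end{itemize}

\begin{lemma}\label{Lemma: Point}
If $Y$ is a point, then $A_m=B_m$. Hence $\cM(G,\mathrm{pt},N)=\cM_C(G,N)$.
\end{lemma}

\begin{proof}
Here $C=\C[\ft]\otimes\C[\Lambda]$ and $\rho_\alpha=e^{\alpha^\vee}$. Compare leading coefficients in the two inclusions of (B2), using (B1). The first inclusion gives $\widetilde B_m[\delta^{-1}]=C^N_m[\delta^{-1}]$. The second becomes an equality at $(\alpha)$, since all $\chi+m$ are invertible there. As $\widetilde B_m$ is free over $\C[\ft][m]$, an element of $\widetilde B_m[\delta^{-1}]$ belongs to $\widetilde B_m$ if and only if it belongs to the localization at every $(\alpha)$. By (B2), this is the condition in Definition \ref{Def: Main}.
\end{proof}

\begin{proposition}\label{Prop: Frames}
Every point of $U/W$ has an \'etale neighborhood $V$ with a $W$-equivariant trivialization $\mathscr C\cong\cO\otimes\C[\Lambda]$ over $V\times_\fc\ft$ which sends each $\rho_\alpha$ to $e^{\alpha^\vee}$. In this trivialization,
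$$\mathscr A|_V=\cO_V\otimes_{\C[\fc]}B_m .$$
\end{proposition}

\begin{proof}
Let $u\in U$ lie over $p\in\ft$. Its stabilizer $W_p$ is the Weyl group of the system $\Phi_p$ of roots vanishing at $p$. Choose a point of $P^\circ$ over $u$ at which $\rho_\alpha=1$ for the simple roots of $\Phi_p$. By \eqref{Eq: Wall} this point is fixed by $W_p$, and so $\rho_\alpha=1$ there for all $\alpha\in\Phi_p$.

The sections of $P^\circ$ through this point, over the henselization of $U$ at $u$, form a torsor under a uniquely divisible group. So one of them is $W_p$-equivariant. For $\alpha\in\Phi_p$, this section is fixed by $s_\alpha$ over $U_\alpha$. Thus $\rho_\alpha^2=1$ along it, and hence $\rho_\alpha=1$. Transport the section by $W$ and spread it out to an \'etale neighborhood.

The last assertion follows from Lemma \ref{Lemma: Point}. Indeed, $V\to\fc$ is flat, and Definition \ref{Def: Main} involves only powers of ideals, finite intersections, increasing unions and $W$-invariants.
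\end{proof}

Let $\lambda$ be maximal in a saturated set $\Pi$, and put $\Pi'=\Pi\setminus\{\lambda\}$. Consider the sheaf $\mathscr G_\lambda=f_\lambda d_\lambda^{-1}L_\lambda^{W_\lambda}[m]$ on $U/W$. By Proposition \ref{Prop: Frames} and (B1), taking the component of weight $\lambda$ gives an exact sequence
\begin{equation}\label{Eq: Sequence}
0\longrightarrow\mathscr A_{\Pi'}\longrightarrow\mathscr A_\Pi\longrightarrow\mathscr G_\lambda\longrightarrow0 .
\end{equation}
We must show that it stays exact on global sections. Call an element of a $\C[\fc][m]$-module \emph{negligible} if its support in $\fc\times\mathbb A^1$ has codimension at least $2$.

\begin{lemma}\label{Lemma: Cokernel}
Every element of the cokernel of $\Gamma(\mathscr A_\Pi)\to\Gamma(\mathscr G_\lambda)$ is negligible.
\end{lemma}

\begin{proof}
Let $\gamma=f_\lambda\sigma/d_\lambda$ with $\sigma\in C_\lambda^{W_\lambda}[m]$, and let $h\in\C[\ft][m]$. Write $\mathrm{Tr}=\sum_{w\in W_\lambda}w$. The element $\sum_{w\in W}w(hf_\lambda\sigma)$ lies in $\Gamma(\mathscr A_\Pi)$ and maps to $\mathrm{Tr}(hd_\lambda)\gamma$.

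Next, let $\alpha$ be a root with $n=\langle\alpha,\lambda\rangle>0$. Put $F=\prod_{\nu\in W\Pi}f_\nu$ and $g_\alpha=Fd_\lambda/\alpha^n$. Apply Proposition \ref{Prop: Extension} to the coefficients of the powers of $m$ in $hf_\lambda\sigma$, and let $x\in C[m]$ be the result. Then
$$Fx/\alpha^n=\delta^{-n}(\delta/\alpha)^nFx$$
is an $s_\alpha$-invariant element of $\widetilde A_m$. The only conjugates of $\lambda$ among its weights are $\lambda$ and $s_\alpha\lambda$. So $\frac12\sum_{w\in W}w(Fx/\alpha^n)$ lies in $\Gamma(\mathscr A_\Pi)$ and maps to $\mathrm{Tr}(hg_\alpha)\gamma$.

Let $\mathfrak a\subset\C[\ft][m]$ be the ideal generated by $d_\lambda$ and the $g_\alpha$. We have shown that $\mathrm{Tr}(\mathfrak a)\gamma$ lies in the image. In particular, so does $(\mathfrak a\cap\C[\fc][m])\gamma$. Since $F$ is prime to $\delta$, the generators of $\mathfrak a$ have no common factor. Thus their zero set has codimension at least $2$.
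\end{proof}

\begin{lemma}\label{Lemma: Purity}
$H^1(U/W,\mathscr G_\lambda)$ has no nonzero negligible element.
\end{lemma}

\begin{proof}
Put $\Sigma=(P\setminus P^\circ)\times\mathbb A^1$. The module in question is isomorphic to a direct summand of $H^1(P^\circ\times\mathbb A^1,\cO)=H^2_\Sigma(C[m])$. Let $\Sigma'\subset\Sigma$ be the preimage of a closed subset of codimension at least $2$ in $\fc\times\mathbb A^1$. Since $H^i_\Sigma(C[m])=0$ for $i<2$, the elements of $H^2_\Sigma(C[m])$ supported on $\Sigma'$ form the module $H^2_{\Sigma'}(C[m])$. By Proposition \ref{Prop: P}, $\Sigma'$ has codimension at least $3$ and $C[m]$ is Cohen--Macaulay. So this module is zero.
\end{proof}

\begin{proposition}\label{Prop: Graded}
The sequence \eqref{Eq: Sequence} is exact on global sections. Thus $A_m$ is filtered by dominant coweights, and
$$\operatorname{gr}A_m=\bigoplus_{\lambda\ \mathrm{dominant}}f_\lambda d_\lambda^{-1}\,C_\lambda^{W_\lambda}[m].$$
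\end{proposition}

\begin{proof}
We use induction on $|\Pi|$, and prove at the same time that $H^1(\mathscr A_\Pi)$ has no nonzero negligible element. The cokernel in Lemma \ref{Lemma: Cokernel} embeds in $H^1(\mathscr A_{\Pi'})$, so it vanishes by induction. Then
$$0\to H^1(\mathscr A_{\Pi'})\to H^1(\mathscr A_\Pi)\to H^1(\mathscr G_\lambda)$$
is exact, and Lemma \ref{Lemma: Purity} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: Monopole}]
Leading terms multiply, and $d_\lambda d_\mu=d_{\lambda+\mu}$. So $\operatorname{gr}A_m$ is isomorphic to the subring $\bigoplus f_\lambda C_\lambda^{W_\lambda}[m]$ of the dominant part of $C_m^N$. This dominant part is finitely generated by Gordan's lemma. It is integral over the subring, because an element $g$ of weight $\lambda$ is a root of $\prod_{w\in W_\lambda}(z-wg)$. By the Artin--Tate lemma, $\operatorname{gr}A_m$ is finitely generated. Hence so are $A_m$ and $A$.

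No $f_\lambda$ vanishes identically at $m=0$. By Proposition \ref{Prop: Graded} and induction on the filtration, setting $m=0$ embeds $A$ in the domain $C[\delta^{-1}]$, and
\begin{equation}\label{Eq: Gr}
\operatorname{gr}A\cong\bigoplus_{\lambda\ \mathrm{dominant}}C_\lambda^{W_\lambda}
\end{equation}
as a module over $\C[\cY/W]$. Here the degrees in the summand $\lambda$ are raised by $\Delta(\lambda)$. Flatness and the formula now follow from \eqref{Eq: Invariants}.

Finally, let $C^N\subset C$ be the image of $C^N_m$ at $m=0$. Then $(C^N)^W\subset A$. So the fraction field of $A$ is $\C(P)^W$, which has transcendence degree $2d+2r$.
\end{proof}

\section{Symplectic Singularities}\label{Sec: Symplectic}

In this section we prove Theorem \ref{Thm: Symplectic}. As in \cite{Zh}, we use the following criterion \cite[Theorem 6]{Na1}; see also \cite{GKKP}.

\begin{theorem}[Namikawa]\label{Thm: Criterion}
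A normal variety with canonical singularities and a symplectic form on its smooth locus has symplectic singularities.
\end{theorem}

Write $\cM=\cM(G,Y,N)$, and let $\cM^\circ\subset\cM$ be the preimage of $U/W$. The form $\Omega=d\theta$ from Lemma \ref{Lemma: Theta} is $W$-invariant, so it is a closed rational $2$-form on $\cM$.

\begin{proposition}\label{Prop: Form}
$\cM$ is normal, and $\Omega$ is a symplectic form on its smooth locus.
\end{proposition}

\begin{proof}
By Proposition \ref{Prop: Frames}, $\cM^\circ$ is \'etale locally $V\times_\fc\cM_C(G,N)$, with $V$ smooth over $\fc$. So $\cM^\circ$ is normal by (B3). Each summand in \eqref{Eq: Gr} has vanishing local cohomology in degrees $0$ and $1$ along the complement of $U/W$. Hence the same holds for $A$, and $A=\C[\cM^\circ]$. Thus $\cM$ is normal, and $\cM\setminus\cM^\circ$ has codimension at least $2$.

It remains to study $\Omega$ on $V\times_\fc\cM_C(G,N)^{\reg}$. In the trivialization of Proposition \ref{Prop: Frames}, the form $\sum x_i\dlog e^{\lambda_i}$ is $W$-invariant. So $\theta_0$ is a $W$-invariant regular form on $V\times_\fc\ft$. Since $W$ is a reflection group, $\theta_0$ descends to a regular form on $V$. Therefore $\Omega=d\theta_0+\Omega_C$ is regular. Its top power is a nonzero constant times $(d\theta_0)^d\wedge\Omega_C^r$. This vanishes nowhere, because $d\theta_0$ is symplectic on the fibers of $V\to\fc$.
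\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: Symplectic}]
By Theorem \ref{Thm: Criterion} and Proposition \ref{Prop: Form}, it is enough to show that $\cM$ has canonical singularities. We compare with the abelian theory, as Bellamy does in \cite{Bel}. The canonical sheaf of $\cM$ is trivialized by $\Omega^{d+r}$, whose pullback to $\C(P)$ is a constant multiple of $\eta_P$.

Let $v$ be a divisorial valuation with center on $\cM$, and let $\tilde v$ be a divisorial valuation of $\C(P)$ over it. Then $a(\tilde v,\eta_P)$ is $a(v,\Omega^{d+r})$ times the ramification index. The ring $C^N$ is integral over $(C^N)^W\subset A$, so $\tilde v$ is nonnegative on $C^N$.

Suppose that $a(\tilde v,\eta_P)\le0$. By Lemma \ref{Lemma: Discrepancy}, $\tilde v$ is trivial on $K$, and $\tilde v(e_i)\ne0$ for some $i$. But $C^N$ contains nonzero $K$-multiples of both $e_i$ and $e_i^{-1}$, which is a contradiction. So $a(v,\Omega^{d+r})$ is a positive integer for every $v$, and $\cM$ has canonical singularities.
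\end{proof}

\subsection{Examples}
When $Y$ is itself a Coulomb branch, gauging it should give the Coulomb branch of a larger group. Here is the simplest case.

\begin{example}
Let $N'$ be a representation of $G$ with weights $\chi_1,\dots,\chi_n$, where $n\ge2$. Let $Y=\{uv=z^n\}=\cM_C(\C^\times,N')$. Then $F_Y=\mathrm{PGL}_n$, and $N'$ gives a homomorphism $G\to F_Y$. After rescaling coordinates,
$$\cY=\Big\{uv=\prod_i(z+\chi_i)\Big\},\qquad L_\lambda=\cO\Big(\sum_i\langle\chi_i,\lambda\rangle D_i\Big),$$
where $D_i=\{u=z+\chi_i=0\}$. Computing orders of vanishing along the $D_i$, we find
$$C=\bigoplus_{\lambda\in\Lambda,\ k\in\mathbb Z}\C[\ft][z]\ \prod_i(z+\chi_i)^{\max(0,-k-\langle\chi_i,\lambda\rangle)}\,u^ke^\lambda ,$$
with $\rho_\alpha=e^{\alpha^\vee}$. This is the Coulomb branch ring of the maximal torus of $G\times\C^\times$ acting on $N'$. No $z+\chi_i$ is proportional to a root, so the proof of Lemma \ref{Lemma: Point} applies. It gives
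$$\cM(G,Y,N)\cong\cM_C(G\times\C^\times,N\oplus N'),$$
where $\C^\times$ scales $N'$ and acts trivially on $N$.
\end{example}

\begin{example}[Argyres--Seiberg duality]
Let $Y=\{z^2=x^4+y^3\}$ be the $E_6$ singularity, with $x,y,z$ in degrees $3,4,6$. Let $G=\SL_2\to F_Y$ be the subgroup of the highest root, and let $N=\C^2$. The duality of \cite{AS}, reduced to three dimensions, predicts that $\cM(\SL_2,Y,\C^2)$ is the Coulomb branch of $\SL_3$ with six flavors. We show that the two have the same Hilbert series.

The class $\iota(\alpha^\vee)$ is minus the fundamental cycle of the minimal resolution. By Lemma \ref{Lemma: Sections} and \cite{Art}, $\overline C_{k\alpha^\vee}=\mathfrak m^k\rho_\alpha^k$ for $k\ge0$, where $\mathfrak m=(x,y,z)$. The ideal $\mathfrak m^k$ has the basis $x^ay^bz^c$ with $c\le1$ and $a+b+c\ge k$. Also $\Delta(k\alpha^\vee)=-k$. Summing over $k$ for each monomial, Theorem \ref{Thm: Monopole} gives
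$$\frac{h}{1-q^2}+\frac{h'-h}{(1-q)^2},\qquad h=\frac{1+q^6}{(1-q^3)(1-q^4)},\quad h'=\frac{1+q^5}{(1-q^2)(1-q^3)} .$$

For $\SL_3$, the dominant coweights are $k(1,0,-1)+l(1,1,-2)$ and $k(1,0,-1)+l(2,-1,-1)$ with $k,l\ge0$. With six flavors they have $\Delta=2k+6l$. So the monopole formula for $\cM_C(\SL_3,(\C^3)^{\oplus6})$ gives
$$\frac1{(1-q^2)(1-q^3)}+\frac{q^2(1+q^6)}{(1-q)^2(1-q^2)(1-q^6)}+\frac{2q^6}{(1-q)(1-q^2)(1-q^6)} .$$
Both expressions are equal to
$$\frac{1-q+2q^3-q^5+q^6}{(1-q)(1-q^2)^2(1-q^3)}=1+2q^2+3q^3+5q^4+7q^5+13q^6+\cdots .$$
Thus $\cM(\SL_2,Y,\C^2)$ is a conical symplectic singularity of dimension $4$ with the predicted Hilbert series. We do not prove here that the two varieties are isomorphic.
\end{example}

\end{document}
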